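\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert_{L^2}}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\Wit}{\triangle_{V/2}^{(0)}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{Step #1.}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Undecidability of compactness of resolvent]{Undecidability of the Compactness of Resolvent for the Fokker-Planck Operator with Polynomial Potential}
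\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether the Fokker-Planck operator with a given polynomial potential has a compact resolvent, even in a fixed dimension and a bounded degree. To each Diophantine equation we attach an explicit polynomial potential for which the Witten Laplacian always has a compact resolvent, while the Fokker-Planck operator has one if and only if the equation has no solution. Hence the Helffer-Nier conjecture cannot be repaired by any algebraic criterion on the coefficients of the potential. We also prove that the conjecture holds, with an explicit criterion, for all polynomials of degree at most three, and that it fails in degree four.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $V\in C^\infty(\R^n)$ be real-valued. This paper is about the Fokker-Planck operator
\begin{equation}\label{FP}
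 P=y\cdot\partial_x-\partial_xV(x)\cdot\partial_y-\triangle_y+\frac{|y|^2}{4}-\frac n2,
 \qquad (x,y)\in\R^{2n},
\end{equation}
with position $x$ and velocity $y$, and about the Witten Laplacian
\[
 \Wit=-\triangle_x+\frac14|\partial_xV(x)|^2-\frac12\triangle_xV(x).
\]
A basic problem in the spectral theory of $P$ is to recognize the potentials for which its resolvent is compact. Helffer and Nier \cite[Conjecture 1.2]{HN} conjectured that they are exactly those for which $\Wit$ has a compact resolvent, and it has been hoped that for polynomial potentials the question could be settled by an algebraic test. Our main result shows that for polynomials the question contains Hilbert's tenth problem.

\begin{theorem}\label{main}
Let $p\in\Z[t_1,\dots,t_m]$, and let $V_p$ be the polynomial with rational coefficients on $\R^n$, $n=5m+14$, given by formula \eqref{Vp} below. For $V=V_p$ the following hold.
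\begin{enumerate}
\item[(i)] The Witten Laplacian $\Wit$ has a compact resolvent.
\item[(ii)] The operator $P$ has a compact resolvent if and only if $p$ has no zero in $\Z^m$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every recursively enumerable set $\mathcal A\subset\N$ there is a polynomial $\mathcal V(b,x)$ with rational coefficients such that, for each $b\in\N$ and $V=\mathcal V(b,\cdot)$, the operator $\Wit$ has a compact resolvent, and $P$ has a compact resolvent if and only if $b\notin\mathcal A$. Consequently there are integers $n_*,d_*$ with the following properties.
\begin{enumerate}
\item[(a)] No algorithm decides, for a rational polynomial $V$ of degree at most $d_*$ on $\R^{n_*}$, whether $P$ has a compact resolvent. This remains true if $\Wit$ is known in advance to have a compact resolvent.
\item[(b)] In the space of real polynomials of degree at most $d_*$ on $\R^{n_*}$, the set of those for which $P$ has a compact resolvent is not semialgebraic. It is not definable in any o-minimal expansion of the real field.
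\end{enumerate}
\end{corollary}

\begin{remark}
We have not tried to minimize the dimension or the degree. By Sun's theorem that solvability over $\Z$ is undecidable in $11$ unknowns \cite{Sun}, the problem with unrestricted degree is undecidable for $n=69$. Property (b) already occurs for $n=7$, see Remark \ref{seven}. The potentials $V_p$ are not bounded from below, and we make no claim about confining polynomials.
\end{remark}

We recall the known criteria. Helffer and Nier \cite[Theorem 1.1]{HN} proved that compactness of the resolvent passes from $P$ to $\Wit$. The converse was obtained by H\'erau-Nier \cite{HerN} and Helffer-Nier \cite{HN} for potentials that are elliptic at infinity, and by Li \cite{Li12} under the sole assumption
\[
 |\partial_x^\alpha V(x)|\le C\big(1+|\partial_xV(x)|^2\big)^{\varrho/2},\qquad|\alpha|=2,
\]
for some $\varrho<4/3$. In \cite{Li18} Li gave sufficient conditions which restrict only the positive eigenvalues of the Hessian. Polynomials of degree at most two were treated by Ben Said, Nier and Viola \cite{BNV}. Ben Said dealt with a class of polynomials having quadratic behavior at infinity \cite{BS1}, and with some homogeneous potentials \cite{BS2}. A recent account is given in \cite[Remark 1.21]{ABL}.

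For $\Wit$ with a polynomial potential of any degree, the nilpotent methods of Helffer-Nourrigat \cite{HNo} yield a sufficient condition in terms of the local minima of the limiting polynomials of $V$ at infinity \cite[Chapter 10]{HN}. An analogous theory for $P$ is asked for in \cite{Li18}, and a complete induction on the degree is set as the goal in \cite{BS1}. Corollary \ref{cor} shows that no such theory can lead to an effective condition that is both necessary and sufficient. In low degree there is such a condition, and we can locate the degree at which the conjecture breaks down. Let $\lambda_-(x)\ge0$ denote the negative part of the smallest eigenvalue of the Hessian of $V$ at $x$.

\begin{theorem}\label{low}
Suppose that the third derivatives of $V$ are bounded, as is the case for polynomials of degree at most three. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $P$ has a compact resolvent;
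\item[(ii)] $\Wit$ has a compact resolvent;
\item[(iii)] $|\partial_xV(x)|+\lambda_-(x)\to+\infty$ as $|x|\to+\infty$.
\end{enumerate}
On the other hand, there is a polynomial of degree four on $\R^7$ for which \emph{(ii)} holds and \emph{(i)} fails.
\end{theorem}

Let us explain how integers enter Theorem \ref{main}. Far from the origin, $V_p$ contains narrow harmonic wells whose frequency ratios are slowly varying coordinates. The oscillations are so fast that the diffusion in $y$ is negligible over many periods. We add two variables to each well. Their effect is to remove every particle that reaches the parabola $Q_2=Q_1^2$, without disturbing the motion elsewhere. Now the oscillator with frequencies $(1,2t)$, $t>0$, has trajectories that stay below this parabola forever if and only if $t$ is an integer. Such trajectories carry approximate first integrals, which destroy the compactness of the resolvent. The Witten Laplacian does not see them, since it only tests states which are Maxwellian in $y$, and from every position some velocities lead to the parabola.

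Several ingredients are borrowed. We use bounded multipliers as in \cite{Li12,Li18}, and limit measures as in geometric control theory \cite{BLR}. Regular first integrals are the obstruction to enhanced dissipation in \cite{CKRZ}, and fast oscillations produce essential spectrum for oscillator chains in \cite{HM}. Realizing a constraint by a stiff potential with constant normal frequency goes back to \cite{RU,Tak}. Undecidability is known for the spectral gap of quantum spin systems \cite{CPW} and for the stability of polynomial vector fields \cite{Kor,SLL}. A Diophantine equation can also be written into an operator of high order by substituting number operators for the unknowns \cite{Kieu}. In our setting the form \eqref{FP} is fixed and only $V$ can be chosen.

Section \ref{s2} collects the estimates that hold for every potential. In Section \ref{s3} we define $V_p$ and show that an integer zero of $p$ prevents compactness. The rest of Theorem \ref{main} is proved in Section \ref{s4}. Corollary \ref{cor} and Theorem \ref{low} are proved in Section \ref{s5}.

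\section{Notation and estimates in the velocity variable}\label{s2}

\subsection{Notation}
We write $\comi{\cdot}=(1+|\cdot|^2)^{1/2}$ and $\psi(\tau)=\tau/\comi\tau$, so that $\psi'(\tau)=\comi\tau^{-3}$. If $\xi$ is a coordinate of $x$, then $y_\xi$ is the corresponding coordinate of $y$. We put
\[
 X=y\cdot\partial_x-\partial_xV\cdot\partial_y,\qquad H=\frac{|y|^2}2+V(x),\qquad d_V=\partial_x+\frac12\partial_xV.
\]
The field $X$ is divergence free and $XH=0$. The closure of $P$ from $C_0^\infty(\R^{2n})$ is maximal accretive, with domain $\{u\in L^2;\ Pu\in L^2\}$ \cite[Proposition 5.5]{HN}, and we still call it $P$. The operator $\Wit$ is associated with the closure of the form $\norm{d_Vg}^2$ on $C_0^\infty(\R^n)$. If $u$ is smooth, compactly supported in $x$ and of Schwartz class in $y$, then
\begin{equation}\label{energy}
 \norm{\partial_yu}^2+\frac14\norm{|y|u}^2=\operatorname{Re}\,\comi{Pu,u}_{L^2}+\frac n2\norm u^2.
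\end{equation}

A \emph{singular sequence} is a sequence $(u_k)$ of such functions with
\[
 \norm{u_k}=1,\qquad\sup_k\norm{Pu_k}<+\infty,\qquad\supp u_k\subset B_k\times\R^n,
\]
where the $B_k$ are open balls of radius one whose centers tend to infinity. It is \emph{Maxwellian} if $u_k=g_k(x)\mathcal M(y)$ with $\mathcal M=(2\pi)^{-n/4}e^{-|y|^2/4}$. We denote by $\mu_k$ the probability measure $|u_k|^2\,dx\,dy$. Constants, including those in $O(\cdot)$, never depend on $k$, and $k$ is always taken large enough.

\begin{lemma}\label{sing}
The operator $P$ has a compact resolvent if and only if there is no singular sequence. The operator $\Wit$ has a compact resolvent if and only if there is no Maxwellian singular sequence.
\end{lemma}

\begin{proof}
A singular sequence is bounded in the graph norm and tends to zero weakly but not strongly, so it prevents compactness. Suppose there is none. Then $\norm{Pu}^2\ge\omega(R)\norm u^2$ for all $u\in C_0^\infty$ supported over a unit ball whose center has norm at least $R$, where $\omega(R)\to+\infty$. Take a partition of unity $\sum\varphi_i(x)^2=1$ subordinate to unit balls, with $\sum|\partial_x\varphi_i|^2$ bounded. Since $[P,\varphi_i]=y\cdot\partial_x\varphi_i$, identity \eqref{energy} gives, for $u\in C_0^\infty(\R^{2n})$,
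\[
 \omega(R)\norm{\mathbf 1_{|x|\ge R+1}u}^2\le\sum_i\norm{P\varphi_iu}^2\le C\big(\norm{Pu}^2+\norm u^2\big).
\]
For $\varphi\in C_0^\infty(\R^n_x)$ we also have the local estimate
\[
 \norm{(1-\triangle_x)^{1/3}\varphi u}+\norm{(1-\triangle_y+|y|^2)^{1/2}\varphi u}\le C_\varphi\big(\norm{Pu}+\norm u\big),
\]
which is \cite[Theorem 1.1]{Li12} for a compactly supported potential equal to $V$ near $\supp\varphi$. The two estimates show that the domain of $P$ is compactly embedded in $L^2$.

Next, $P(g\mathcal M)=(y\cdot d_Vg)\mathcal M$, so $\norm{P(g\mathcal M)}=\norm{d_Vg}$. The second assertion follows by the same argument, using $[d_V,\varphi_i]=\partial_x\varphi_i$ and Rellich's theorem.
\end{proof}

\subsection{Multiplier estimates}
In this subsection $(u_k)$ is a singular sequence for an arbitrary potential.

\begin{lemma}\label{basic}
\emph{(i)} We have $\int|y|^2d\mu_k\le C$. Hence $\int_E\comi y\,d\mu_k\le C\mu_k(E)^{1/2}$ for all Borel sets $E$.

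\emph{(ii)} If every section of $E$ in the direction of a given coordinate $y_\xi$ has length at most $\delta$, then $\mu_k(E)\le C\delta$.

\emph{(iii)} If $a\in C^1(B_k\times\R^n)$ is real and $\partial_xa$ has polynomial growth in $y$, then
\[
 \Big|\int Xa\,d\mu_k\Big|\le C\sup\big(|a|+|\partial_ya|\big).
\]
\end{lemma}

\begin{proof}
By \eqref{energy}, $\norm{\partial_yu_k}$ and $\norm{|y|u_k}$ are bounded. This gives (i). On each line parallel to the $y_\xi$ axis we have $\sup|u_k|^2\le2\int|u_k||\partial_{y_\xi}u_k|\,dy_\xi$, which gives (ii). For (iii), integration by parts yields $\int Xa\,d\mu_k=-2\operatorname{Re}\comi{Xu_k,au_k}_{L^2}$, and
\[
 \comi{Xu_k,au_k}_{L^2}=\comi{Pu_k,au_k}_{L^2}-\comi{\partial_yu_k,\partial_y(au_k)}_{L^2}-\int a\Big(\frac{|y|^2}4-\frac n2\Big)d\mu_k.\qedhere
\]
\end{proof}

The next lemma says that $\mu_k$ gives little mass to a region where one component of the force is either large or strongly repulsive.

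\begin{lemma}\label{expel}
Let $\xi$ be a coordinate of $x$ in some orthonormal affine frame, let $K,\lambda\ge1$, and let $\chi\in C^1(B_k)$ satisfy $0\le\chi\le1$ and $|\partial_x\chi|\le K$. Suppose that one of the inequalities
\[
 \mathrm{(a)}\quad|\partial_\xi V|\ge\lambda,\qquad\qquad
 \mathrm{(b)}\quad-\sgn(\xi)\,\partial_\xi V\ge\lambda^2|\xi|-K
\]
holds throughout the set where $\chi\ne0$. Then $\int\chi\,d\mu_k\le C(K/\lambda)^{1/4}$.
\end{lemma}

\begin{proof}
In case (a) take $a=-\chi\sgn(\partial_\xi V)\psi(y_\xi)$. This function is $C^1$, since the sign is locally constant near $\supp\chi$, and
\[
 Xa\ge\lambda\chi\psi'(y_\xi)-K|y|.
\]
In case (b) take $a=\chi\psi(\lambda\xi)\psi(y_\xi)$. Then
\[
 Xa\ge\lambda\chi\big\{y_\xi\psi(y_\xi)\psi'(\lambda\xi)+\lambda\xi\,\psi(\lambda\xi)\psi'(y_\xi)\big\}-2K\comi y.
\]
Let $0<\delta\le1$ and $E=\{\delta\le|y_\xi|\le1/\delta\}$. The two terms in braces are nonnegative. On $E$, the first is at least $\delta^2/C$ if $|\lambda\xi|\le1$, and the second is at least $\delta^3/C$ otherwise. So in both cases $Xa\ge C^{-1}\lambda\delta^3\chi\mathbf 1_E-2K\comi y$. Lemma \ref{basic} now gives
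\[
 \int\chi\,d\mu_k\le\frac{CK}{\lambda\delta^3}+\mu_k(E^c)\le\frac{CK}{\lambda\delta^3}+C\delta.
\]
We may assume $K\le\lambda$, and we choose $\delta=(K/\lambda)^{1/4}$.
\end{proof}

\section{Proof of Theorem \ref{main}: the first part}\label{s3}

\subsection{The potential}
Set $M=m+1$ and
\[
 \tilde p(t_1,\dots,t_M)=p(t_1-t_M,\dots,t_m-t_M).
\]
If $p$ has an integer zero, then $\tilde p$ has a zero whose coordinates are positive integers. If $p$ has no integer zero, neither has $\tilde p$.

The position variable consists of the scalars $s,\ell,w_*$, a vector $r=(r_0,\dots,r_M)$, and $M+1$ \emph{blocks} numbered $j=0,\dots,M$. Each block has its own variables $(q,z,w)\in\R^d\times\R\times\R$ and its own frequencies $\omega_i$, namely
\begin{equation}\label{freq}
\begin{aligned}
 &d=3,&&(\omega_1^2,\omega_2^2,\omega_3^2)=(s^2,r_0^2,3s^2)&&\text{for }j=0,\\
 &d=2,&&(\omega_1^2,\omega_2^2)=(s^2,4r_j^2)&&\text{for }1\le j\le M.
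\end{aligned}
\end{equation}
The total dimension is $n=5M+9=5m+14$. The vector formed by $w_*$ and all the block variables is denoted by $f$. We attach the index $j$ to the quantities of a block only when several blocks appear together.

In each block we define the polynomials
\begin{gather*}
 Q=sq,\qquad h=h(Q)=Q_1^2+\dots+Q_{d-1}^2-Q_d,\qquad D=1+s^2h^2,\\
 \Gamma=s^{12}D,\qquad\sigma=\Gamma z,\qquad\eta=z(\sigma-1),\qquad\kappa=4\sigma-3-2(s^{12}z)^{30},
\end{gather*}
and the block potential
\begin{equation}\label{W}
 W=\frac12\sum_{i=1}^d\omega_i^2q_i^2+\frac12s^{800}\eta^2+\frac12s^{56}\kappa\,w^2.
\end{equation}
Note that $\kappa=4\sigma-3-2(\sigma/D)^{30}$ for $s\neq0$. For $t=(t_0,t')\in\R\times\R^M$ let
\[
 S(t)=4\tilde p(t')^2+4(t_0^2-2)^2(1+|t'|^2).
\]
Fix an integer $N\ge\max(\deg p,3)$. Then $s^{2N}S(r/s)$ is a nonnegative polynomial in $(s,r)$. We set
\begin{equation}\label{Vp}
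 V_p=\sum_{j=0}^MW_j+\frac12c\,w_*^2-\ell^2|f|^2,\qquad
 c=s^{2N}\big(1-S(r/s)\big)-|r|^2-\ell^{4N}.
\end{equation}

The terms play the following roles when $s$ is large. The second term of \eqref{W} has two valleys, $\sigma=0$ and $\sigma=1$. On the first one $\kappa=-3$, so particles escape in the direction $w$. On the second one $\kappa=1-2D^{-30}$, which is close to $1$ except in a thin layer around the paraboloid $h=0$. In the middle of this layer $\kappa$ is negative, so the paraboloid absorbs particles. Block $j\ge1$ tests whether $t_j=r_j/s$ is an integer. The variable $w_*$ expels the particle unless $S(t)\le1+o(1)$. Block $0$ prevents $t'$ from going to infinity, because $t_0^2$ would then tend to $2$. The variable $\ell$ keeps $f$ bounded. The exponents are chosen only to separate the scales.

From now until the end of Section \ref{s4}, $V=V_p$.

\subsection{The motion in one block}
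Fix a block. Let $B_k$ be unit balls, let $s_k$ be the $s$-coordinate of the center of $B_k$, and put $\eps=1/s_k$. We assume that $s_k\to+\infty$ and that, uniformly on $B_k$,
\begin{equation}\label{hyp}
 |f|\le C,\qquad\ell^2\le Cs,\qquad\omega_i^2/s^2\to\alpha_i^2\quad\text{with }\alpha_i>0\quad(1\le i\le d).
\end{equation}
The function $D\ge1$ is a polynomial of degree $6$ in $s$ whose coefficients are polynomials in the bounded variable $q$. Hence $D$ and its derivatives are $O(\eps^{-6})$ on $B_k$, and
\begin{equation}\label{der}
 \Gamma+|\partial_x\sigma|\le C\eps^{-18},\qquad
 |\partial_x(\Gamma^{-1})|\le C\eps^6,\qquad|\partial_x^2(\Gamma^{-1})|\le C.
\end{equation}
In the tube $\mathcal T_k=\{x\in B_k;\ |\sigma-1|\le2\eps^{62}\}$ we introduce the corrected velocity
\[
 Y=y_q+\beta y_z\in\R^d,\qquad\beta=\frac{\sigma^2}{2\sigma-1}\,\partial_q(\Gamma^{-1}).
\]
Below, $\nabla h$ is the gradient of $h$ with respect to $Q$.

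\begin{lemma}\label{motion}
Assume \eqref{hyp}. On $\mathcal T_k\times\R^n$ we have $|\beta|\le C\eps^6$ and
\begin{equation}\label{eqm}
 \eps XQ=Y+O(\eps\comi y),\qquad
 \eps XY=-AQ-\Lambda\,h\nabla h+O(\eps\comi y^2).
\end{equation}
Here $A$ is the diagonal matrix with entries $\eps(\omega_i^2-2\ell^2)/s$, which tend to $\alpha_i^2$ uniformly, and $\Lambda$ is a function with $0\le\Lambda\le C\eps^4|h|^{-62}$.
\end{lemma}

\begin{proof}
The derivative of $\sigma^2/(2\sigma-1)$ vanishes at $\sigma=1$, so it is $O(\eps^{62})$ on $\mathcal T_k$. With \eqref{der} this gives $|\beta|\le C\eps^6$ and $|\partial_x\beta|\le C$. The first formula in \eqref{eqm} follows from $XQ=sy_q+y_sq$ and $\eps s=1+O(\eps)$.

Let $Z_i=\partial_{q_i}+\beta_i\partial_z$. Then
\[
 XY_i=-Z_iV+y_z\,y\cdot\partial_x\beta_i=-Z_iV+O(|y|^2).
\]
Since $\beta_i=-z^2\partial_{q_i}\Gamma/(2\sigma-1)$, we find
\[
 Z_i\eta=0,\qquad Z_i\sigma=\frac{\sigma(\sigma-1)}{2\sigma-1}\,\frac{\partial_{q_i}D}{D}=O(\eps^{56}).
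\]
In particular the stiff term $s^{800}\eta^2/2$ does not contribute to $Z_iV$. Using $\partial_{q_i}D=2s^3h\,\partial_ih$, we get
\[
 Z_i\kappa=120\,s^3\sigma^{30}D^{-31}h\,\partial_ih+O(\eps^{56}).
\]
Outside $W$, the only term of $V$ that depends on $(q,z)$ is $-\ell^2|f|^2$. Therefore
\[
 Z_iV=(\omega_i^2-2\ell^2)q_i+60\,s^{59}w^2\sigma^{30}D^{-31}h\,\partial_ih+O(1).
\]
This is the second formula, with $\Lambda=60\,\eps s^{59}w^2\sigma^{30}D^{-31}$. The bound on $\Lambda$ follows from $D\ge s^2h^2$.
\end{proof}

The limiting motion is thus the flow of the field
\[
 X_\alpha=Y\cdot\partial_Q-\sum_{i=1}^d\alpha_i^2Q_i\partial_{Y_i}
\]
on $\R^{2d}$, apart from a force which is concentrated near $h=0$ and always points toward $h=0$.

\subsection{An integer zero gives a singular sequence}

\begin{proposition}\label{yes}
If $p$ has a zero in $\Z^m$, then $P$ does not have a compact resolvent.
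\end{proposition}

\begin{proof}
Choose a zero $t'$ of $\tilde p$ with positive integer coordinates. Choose a rational $t_0>0$ so close to $\sqrt2$ that $S(t)<1$. Let $B_k$ be the unit ball centered at the point where $s=k$, $r=kt$, $\ell=0$ and $f=0$, so that $\eps=1/k$. Then \eqref{hyp} holds in every block, with $\alpha=(1,t_0,\sqrt3)$ for $j=0$ and $\alpha=(1,2t_j)$ for $j\ge1$. Moreover $A=\operatorname{diag}(\alpha_i^2)+O(\eps)$.

\step{I} For each $j$ we construct a nonzero $G_j\in C_0^\infty(\R^{2d})$, supported in $\{h>0\}$, with $X_\alpha G_j=0$.

For $j\ge1$ the flow is $2\pi$-periodic. Along the trajectory $Q=(R\sin\tau,-\cos2t_j\tau)$ we have $h=R^2\sin^2\tau+\cos2t_j\tau$. This is positive for all $\tau$ if $R$ is large, because the cosine equals $1$ at the zeros of the sine. We obtain $G_j$ by averaging over the flow a nonnegative bump function concentrated near one point of this orbit.

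For $j=0$ the flow in the first two degrees of freedom is periodic. Choose $\phi$ such that $\sin\tau$ and $\sin(t_0\tau+\phi)$ have no common zero. For large $R$, the trajectory $(Q_1,Q_2)=R(\sin\tau,\sin(t_0\tau+\phi))$ stays in $\{Q_1^2+Q_2^2>1\}$. Averaging gives an invariant function of $(Q_1,Q_2,Y_1,Y_2)$ supported in this set. We multiply it by a nonzero smooth function of $Y_3^2+3Q_3^2$ supported where $Y_3^2+3Q_3^2<1$.

\step{II} Let $\Omega_k$ be the set of $x\in B_k$ with $|\sigma_j-1|<\eps^{62}$ for all $j$. Let $\chi$ be a smooth function supported in the ball of radius $1/2$, with $\chi(0)=1$. Let $\Theta\in C^\infty(\R)$ be equal to $1$ on $]-\infty,E_0]$ and to $0$ on $[E_0+1,+\infty[$. We put
\[
 u_k=\mathbf 1_{\Omega_k}(x)\,\chi(s-k,r-kt,\ell)\,\Theta(H)\prod_{j=0}^MG_j(Q_j,Y_j).
\]
At the points of $\Omega_k\times\R^n$ where $\chi\prod G_j\neq0$, each $Q_j$ is bounded and $C^{-1}\le h(Q_j)\le C$. Thus $z_j$ is of exact order $\eps^{14}$, $\kappa_j=1+o(1)$ and $c=k^{2N}(1-S(t)+o(1))$. At these points $H=(1+o(1))H_0+o(1)$, where
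\[
 2H_0=|y|^2+\sum_{j=0}^M\Big(\sum_i\alpha_{j,i}^2Q_{j,i}^2+k^{800}\eta_j^2+k^{56}w_j^2\Big)+(1-S(t))k^{2N}w_*^2.
\]
It follows that the variables
\begin{equation}\label{newvar}
 s-k,\quad r-kt,\quad\ell,\quad Q_j,\quad k^{400}\eta_j,\quad k^{28}w_j,\quad k^Nw_*,\quad y
\end{equation}
are bounded on the support of $u_k$. In particular $f=o(1)$ and $\sigma_j-1=\eta_j/z_j=O(\eps^{386})$ there. So the support stays away from the boundary of $\Omega_k$, and $u_k\in C_0^\infty(B_k\times\R^n)$.

The variables \eqref{newvar} are coordinates on $\Omega_k\times\R^n$. The Jacobian matrix is triangular, with $\partial Q_j/\partial q_j=s\,\mathrm{Id}$ and $\partial\eta_j/\partial z_j=2\sigma_j-1$. Hence its determinant is $J_k(1+o(1))$ for a constant $J_k$. In these coordinates $u_k$ is supported in a fixed ball and converges pointwise to $\chi\,\Theta(H_0)\prod G_j(Q_j,y_{q_j})$. This limit is independent of $k$, and it is not identically zero if $E_0$ is large. Consequently
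\begin{equation}\label{vol}
 \operatorname{meas}(\supp u_k)\le C\norm{u_k}^2.
\end{equation}

\step{III} On the support of $u_k$, the velocity $y$ and the $y$-derivatives of $H$ and $Y_j$ up to order two are bounded. Hence $(P-X)u_k=O(1)$. We also have $X\Theta(H)=0$ and $X\chi=O(1)$. Finally $\Lambda=O(\eps^4)$ on the support, so Lemma \ref{motion} gives
\[
 X\big(G_j(Q_j,Y_j)\big)=\eps^{-1}\big(X_\alpha G_j+O(\eps)\big)=O(1).
\]
Thus $|Pu_k|\le C$ pointwise. By \eqref{vol}, $u_k/\norm{u_k}$ is a singular sequence, and Lemma \ref{sing} applies.
\end{proof}

\section{Proof of Theorem \ref{main}: the second part}\label{s4}

We now show that every singular sequence lives on trajectories that avoid the paraboloid. For $(Q,Y)\in\R^{2d}$ we write
\[
 Q_i(\tau)=Q_i\cos\alpha_i\tau+\alpha_i^{-1}Y_i\sin\alpha_i\tau
\]
for the position at time $\tau$ under the flow of $X_\alpha$.

\begin{proposition}\label{limit}
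Let $(u_k)$ be a singular sequence, and suppose that $s_k\to+\infty$ and that \eqref{hyp} holds for some block. Then, along a subsequence, the images of $\mu_k$ under $(x,y)\mapsto(Q,y_q)$ converge weakly to a probability measure $\nu$ on $\R^{2d}$ with the following properties.
\begin{enumerate}
\item[(i)] A Borel set is $\nu$-null if all its sections in the direction $Y_d$ have length zero.
\item[(ii)] For $\nu$-almost every $(Q,Y)$ we have $h(Q(\tau))>0$ for all $\tau\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed in five steps.

\step{I} \emph{The mass concentrates in the tube.} On $B_k$ we have
\[
 \partial_zV=s^{800}\,\Gamma^{-1}\sigma(\sigma-1)(2\sigma-1)+O(\eps^{-416}),
\]
where the remainder is $\frac12s^{56}w^2\partial_z\kappa-2\ell^2z$. Let $F=\{0,\frac12,1\}$. By \eqref{der}, $|\partial_zV|\ge C^{-1}\eps^{-720}$ wherever $\dist(\sigma,F)\ge\eps^{62}/2$. We apply Lemma \ref{expel}(a) with a cutoff function of $\sigma$, for which $K=C\eps^{-80}$. This gives
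\begin{equation}\label{loc1}
 \mu_k\big(\dist(\sigma,F)\ge\eps^{62}\big)\le C\eps^{160}.
\end{equation}
Next, $-\sgn(w)\partial_wV=(2\ell^2-s^{56}\kappa)|w|\ge\frac14s^{56}|w|$ wherever $\kappa\le-\frac14$. Also $|\partial_x\kappa|\le C\eps^{-18}$ wherever $|\sigma|\le3$. We apply Lemma \ref{expel}(b) with a cutoff function of $(\kappa,\sigma)$, with $K=C\eps^{-18}$ and $\lambda=\eps^{-28}/C$. This gives
\begin{equation}\label{loc2}
 \mu_k\big(\kappa\le-\tfrac12,\ |\sigma|\le2\big)\le C\eps^{5/2}.
\end{equation}
Since $\kappa\le4\sigma-3$, the set in \eqref{loc2} contains the points where $\sigma$ is within $\eps^{62}$ of $0$ or $\frac12$. It also contains the points of $\mathcal T_k$ where $|h|\le\eps/20$. Indeed, at these points $D\le1.003$ and $\kappa=1-2D^{-30}+o(1)\le-\frac12$.

Let $\chi_k=\chi_0(\eps^{-62}(\sigma-1))$, where $\chi_0\in C_0^\infty(]-2,2[)$, $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. From \eqref{loc1}, \eqref{loc2} and Lemma \ref{basic}(i) we obtain
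\begin{equation}\label{core}
 \int\chi_k\,d\mu_k\to1,\qquad\int_{|h|\le\eps/20}\chi_k\comi y\,d\mu_k\le C\eps^{5/4},
\end{equation}
as well as $\int|X\chi_k|\,d\mu_k\le C\eps^{-80}(\eps^{160})^{1/2}=C$. So Lemma \ref{basic}(iii), applied to $\chi_ka$, yields
\begin{equation}\label{mult}
 \Big|\int\chi_k\,Xa\,d\mu_k\Big|\le C\sup\big(|a|+|\partial_ya|\big)
\end{equation}
for multipliers $a$ defined on $\mathcal T_k\times\R^n$. Let $\nu_k$ be the image of $\chi_k\mu_k$ under the map $(Q,Y)$. By \eqref{core} and $|Y-y_q|\le C\eps^6|y|$, it is enough to study the limits of $\nu_k$.

\step{II} \emph{Tightness and property} (i). Let $\hat Q=(Q_1,\dots,Q_{d-1},2Q_d)$, so that $\hat Q\cdot\nabla h=2h$. Take $a=\psi(\eps\hat Q\cdot Y)$. Since $\eps|Q|\le C$, both $a$ and $\partial_ya$ are bounded, and $\psi'(\eps\hat Q\cdot Y)\ge C^{-1}\comi y^{-3}$. By \eqref{eqm},
\[
 \eps X(\hat Q\cdot Y)=-\hat Q\cdot AQ-2\Lambda h^2+O(\comi y^2)\le-C^{-1}|Q|^2+C\comi y^2.
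\]
Hence \eqref{mult} gives $\int\chi_k\comi y^{-3}|Q|^2d\mu_k\le C$. Together with Lemma \ref{basic}(i), this shows that $(\nu_k)$ is tight. We pass to a subsequence converging weakly to a probability measure $\nu$. Since $\int|Y|^2d\nu_k\le C$, the function $\comi Y$ is uniformly integrable for the $\nu_k$.

Let $E$ be a compact set whose sections in the direction $Y_d$ have length zero, and let $E_\delta$ be its open $\delta$-neighborhood. By compactness, the supremum of the lengths of the sections of $E_\delta$ tends to zero with $\delta$. When the other variables are fixed, $Y_d$ is a translate of $y_{q_d}$. So Lemma \ref{basic}(ii) shows that $\nu(E)\le\liminf_k\nu_k(E_\delta)$ tends to zero with $\delta$. Property (i) follows by inner regularity.

\step{III} \emph{Invariance away from the paraboloid.} Let $\Sigma=\{(Q,Y);\ h(Q)=0\}$ and let $a\in C_0^\infty(\R^{2d}\setminus\Sigma)$ be real. On the support of $a$ we have $\Lambda=O(\eps^4)$, so \eqref{eqm} gives
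\[
 \eps X\big(a(Q,Y)\big)=X_\alpha a+o(1)\comi y^2.
\]
Multiplying \eqref{mult} by $\eps$ and letting $k\to\infty$, we get
\begin{equation}\label{inv}
 \int X_\alpha a\,d\nu=0.
\end{equation}

\step{IV} \emph{No mass arrives at the paraboloid.} Fix a nonnegative $\zeta\in C_0^\infty(\R^d)$ and set
\[
 \mathfrak n=\nabla h(Q)\cdot Y,\qquad\Psi=\zeta(Q)\,\frac{\mathfrak n}{\comi Y}.
\]
The function $\Psi$ and its first derivatives are bounded, and
\begin{equation}\label{sign}
 \nabla h\cdot\partial_Y\Psi=\zeta\,\frac{|\nabla h|^2\comi Y^2-\mathfrak n^2}{\comi Y^3}\ge0.
\end{equation}
Let $\gamma$ be smooth, odd and nondecreasing, equal to $0$ near the origin and to $1$ on $[1/20,+\infty[$. For fixed $\rho\in\,]0,1[$ and $\eps<\rho$ put
\[
 \phi(h)=\gamma(h/\eps)\,(1-|h|/\rho)_+^2.
\]
This $C^1$ function vanishes for $|h|\ge\rho$. It satisfies $|\phi|\le1$, $h\phi(h)\ge0$ and $|\phi'|\le C/\eps$. Moreover $-2/\rho\le\phi'\le0$ for $|h|\ge\eps/20$, and $\phi'\le-1/\rho$ for $\eps/20\le|h|\le\rho/2$.

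We take $a=\phi(h)\Psi$. By \eqref{eqm},
\[
 \eps Xa=\phi'(h)\Psi\big(\mathfrak n+O(\eps\comi y)\big)
 +\phi(h)\big(Y\cdot\partial_Q\Psi-AQ\cdot\partial_Y\Psi\big)
 -\Lambda\,h\phi(h)\,\nabla h\cdot\partial_Y\Psi+O(\eps\comi y^2).
\]
The term containing $\Lambda$ is the only one for which we have no bound, and by \eqref{sign} it is nonpositive. Dropping it, we obtain
\[
 \frac1\rho\mathbf 1_{\{|h|<\rho/2\}}\frac{\zeta\mathfrak n^2}{\comi Y}
 \le-\eps Xa+C\comi Y\mathbf 1_{\{|h|\le\rho,\ Q\in\supp\zeta\}}
 +\frac C\eps\comi y\mathbf 1_{\{|h|\le\eps/20\}}+\frac{C\eps}\rho\comi y^2,
\]
with $C$ independent of $\rho$. We integrate against $\chi_k\mu_k$. The first term on the right contributes $O(\eps)$ by \eqref{mult}, the third $O(\eps^{1/4})$ by \eqref{core}, and the last $O(\eps/\rho)$. The set on the left is open and the set in the second term is closed. So in the limit
\begin{equation}\label{flux0}
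 \int_{|h|<\rho/2}\frac{\zeta\mathfrak n^2}{\comi Y}\,d\nu\le C\rho\int_{|h|\le\rho,\ Q\in\supp\zeta}\comi Y\,d\nu.
\end{equation}
Letting $\rho\to0$ shows that $\mathfrak n=0$ at $\nu$-almost every point of $\Sigma$. But $\partial_{Y_d}\mathfrak n=-1$, so the set $\{\mathfrak n=0\}$ is $\nu$-null by (i). Hence $\nu(\Sigma)=0$. The integral on the right of \eqref{flux0} therefore tends to zero with $\rho$, and we conclude that
\begin{equation}\label{flux}
 \int_{|h|<\rho}\frac{\zeta\mathfrak n^2}{\comi Y}\,d\nu=o(\rho)\qquad\text{as }\rho\to0.
\end{equation}

\step{V} \emph{Property} (ii). Let $\Phi_\tau$ be the flow of $X_\alpha$. Suppose that the forward orbit of a point $m_0\notin\Sigma$ meets $\Sigma$ for the first time at $m_1=\Phi_Tm_0$, and that $\mathfrak n(m_1)\ne0$. Let $U$ be a small neighborhood of $m_1$ in $\Sigma$ and let $T'>T$ be close to $T$. By transversality, $(\tau,m')\mapsto\Phi_{-\tau}m'$ is a diffeomorphism from $]0,T'[\,\times U$ onto an open subset of $\R^{2d}\setminus\Sigma$ containing $m_0$. In these coordinates \eqref{inv} says that $\nu=d\tau\otimes\nu'$ for a measure $\nu'$ on $U$. For small $\rho$ and a suitable $\zeta$, we have $|h|<\rho$ and $\zeta\mathfrak n^2/\comi Y\ge1/C$ on $]0,\rho/C[\,\times U$. Thus \eqref{flux} gives $\nu'(U)=0$, and $m_0\notin\supp\nu$.

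It remains to treat the points whose forward orbit is tangent to $\Sigma$ at some time. They form a countable union of compact sets. Fix all the variables except $Y_d$. Then
\[
 h(Q(\tau))=\theta(\tau)-\alpha_d^{-1}Y_d\sin\alpha_d\tau
\]
with a smooth function $\theta$ independent of $Y_d$. Suppose this function of $\tau$ has a double zero. If $\sin\alpha_d\tau\ne0$ at that zero, then $Y_d$ is a critical value of $\alpha_d\theta(\tau)/\sin\alpha_d\tau$. Otherwise $Y_d=\pm\theta'(\tau)$ with $\tau\in\pi\alpha_d^{-1}\Z$. By Sard's theorem these values of $Y_d$ form a set of length zero. So the points in question form a $\nu$-null set, by (i).

We have shown that $h(Q(\tau))$ never vanishes for $\tau\ge0$, for $\nu$-almost every $(Q,Y)$. Since $Q_d(\tau)\le0$ at some positive time, and $h\ge0$ at that time, the sign is positive.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
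Let $(u_k)$ be any singular sequence. We pass to subsequences freely. From \eqref{Vp},
\[
 -\sgn(\ell)\,\partial_\ell V\ge2|f|^2|\ell|,\qquad
 -\sgn(w_*)\,\partial_{w_*}V\ge-c\,|w_*|.
\]
We apply Lemma \ref{expel}(b) with $\chi=1$, first to $\xi=\ell$ and then to $\xi=w_*$. It shows that $|f|\le C$ on $B_k$, and that $c\ge-C$ at some point $x^k\in B_k$. At $x^k$ we thus have
\[
 s^{2N}S(r/s)+|r|^2+\ell^{4N}\le s^{2N}+C.
\]
The three terms on the left are nonnegative and $|x^k|\to+\infty$. Hence $|s|\to+\infty$, and $\ell^2\le C|s|$ on $B_k$. Since $V$ is unchanged when $s$, $r$ and all the $q_j$ change sign, we may assume $s_k\to+\infty$.

Let $t^k=(t_0^k,t'^k)$ be the value of $r/s$ at $x^k$. Then $S(t^k)\le1+o(1)$, so that
\begin{equation}\label{constraint}
 |\tilde p(t'^k)|\le\frac12+o(1),\qquad\big|(t_0^k)^2-2\big|\,\comi{t'^k}\le\frac12+o(1).
\end{equation}
If a coordinate $t_j^k$ has a finite limit $t_j$, then $r_j/s\to t_j$ uniformly on $B_k$. If moreover $t_j\ne0$, then \eqref{hyp} holds for block $j$. By \eqref{constraint} we may assume $t_0^k\to t_0\ne0$. So Proposition \ref{limit} always applies to block $0$, with $\alpha=(1,|t_0|,\sqrt3)$. Let $\nu_0$ be the resulting measure.

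\medskip\noindent\emph{Proof of} (i). If $(u_k)$ is Maxwellian, then $\nu_0$ is the product of a probability measure in $Q$ and the standard Gaussian measure in $Y$. At time $\tau_0=\pi/(2\sqrt3)$ we have $Q_3(\tau_0)=Y_3/\sqrt3$. So for every $Q$, the set of $Y$ for which $h(Q(\tau_0))<0$ is open and nonempty. This contradicts Proposition \ref{limit}(ii). There is therefore no Maxwellian singular sequence, and $\Wit$ has a compact resolvent by Lemma \ref{sing}.

\medskip\noindent\emph{Proof of} (ii). In view of Lemma \ref{sing} and Proposition \ref{yes}, we have to deduce from the existence of $(u_k)$ that $\tilde p$ has an integer zero.

Suppose first that $|t'^k|\to+\infty$. Then $t_0^2=2$ by \eqref{constraint}. The numbers $1,\sqrt2,\sqrt3$ are linearly independent over $\mathbb Q$. By Kronecker's theorem, every trajectory of block $0$ comes arbitrarily close, at positive times, to the point $Q=(0,0,R)$, where $R\ge0$ is the amplitude of $Q_3(\tau)$. At that point $h=-R$. Proposition \ref{limit}(ii) then forces $R=0$, and hence $Y_3=0$, $\nu_0$-almost everywhere. This contradicts Proposition \ref{limit}(i).

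We may therefore assume that $t'^k\to t'=(t_1,\dots,t_M)$, and then $|\tilde p(t')|\le\frac12$. Let $j\ge1$ be such that $t_j\ne0$. Proposition \ref{limit} provides a trajectory with frequencies $(1,2|t_j|)$ such that $Q_2(\tau)<Q_1(\tau)^2$ for all $\tau\ge0$. The function $Q_1$ vanishes at the times $\tau_1+\pi l$, $l\in\N$, for some $\tau_1\ge0$. At these times
\[
 Q_2(\tau_1+\pi l)=\operatorname{Re}\big(b\,e^{2\pi i\,t_jl}\big)<0
\]
for some complex number $b\neq0$. If $t_j$ were not an integer, the points $b\,e^{2\pi i\,t_jl}$ would either be dense in a circle centered at $0$ or form a finite set with barycenter $0$. In neither case could they lie in an open half-plane bounded by a line through $0$. Thus $t'\in\Z^M$. The integer $\tilde p(t')$ has modulus at most $\frac12$, so it is zero. This proves Theorem \ref{main}. \qed

\begin{remark}\label{seven}
Delete $r$ and all the blocks but one, with $d=2$. Give this block the frequencies $(s,2ts)$, where $t>0$ is now a constant, and take $c=s^6-\ell^{12}$ in \eqref{Vp}. We get a potential on $\R^7$ which is polynomial in $(t,x)$. The arguments above apply unchanged to the remaining block. They show that $P$ has a compact resolvent if and only if $t$ is not an integer.
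\end{remark}

\section{Proofs of Corollary \ref{cor} and Theorem \ref{low}}\label{s5}

\begin{proof}[Proof of Corollary \ref{cor}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat}, there is a polynomial $p(b,t)$ with integer coefficients such that, for $b\in\N$, the polynomial $p(b,\cdot)$ has a zero in $\Z^m$ if and only if $b\in\mathcal A$. We use the same integer $N\ge\max(\deg p,3)$ for all $b$. Then \eqref{Vp} defines a polynomial $\mathcal V(b,x)=V_{p(b,\cdot)}(x)$, and the first assertion follows from Theorem \ref{main}.

Now take for $\mathcal A$ a set that is recursively enumerable but not recursive. Let $n_*$ be the dimension of $x$ and $d_*$ the degree of $\mathcal V$ in $x$. An algorithm as in (a) would decide membership in $\mathcal A$. If the set in (b) were definable in an o-minimal structure, its preimage under $b\mapsto\mathcal V(b,\cdot)$ would be a finite union of points and intervals. Then $\mathcal A$ would be finite or cofinite in $\N$, which is absurd.
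\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Lemma \ref{sing} shows that (i) implies (ii).

\step{I} \emph{\textup{(ii)} implies \textup{(iii)}.} Suppose $|\partial_xV|+\lambda_-$ is bounded along a sequence $x^k$ tending to infinity. Let $L_k$ be the positive part of the Hessian of $V$ at $x^k$. For $|\xi|\le1$ we have $\partial_xV(x^k+\xi)=L_k\xi+O(1)$. Let $\chi\in C_0^\infty(\{|\xi|<1\})$ be equal to $1$ for $|\xi|\le1/2$, and put $g_k(x^k+\xi)=\chi(\xi)e^{-\xi\cdot L_k\xi/4}$. Then
\[
 \norm{d_Vg_k}^2\le C\int_{|\xi|\le1}e^{-\xi\cdot L_k\xi/2}d\xi
 \le2^nC\int_{|\xi|\le1/2}e^{-\xi\cdot L_k\xi/2}d\xi\le2^nC\norm{g_k}^2,
\]
where the middle inequality follows by scaling, since $L_k\ge0$. This gives a Maxwellian singular sequence.

\step{II} \emph{\textup{(iii)} implies \textup{(i)}.} Suppose there is a singular sequence. Take orthonormal coordinates $\xi$ which are centered at the center of $B_k$ and diagonalize the Hessian there, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. On the cube $[-1,1]^n$,
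\[
 \partial_{\xi_i}V=b_i+\lambda_i\xi_i+O(1).
\]
By Lemma \ref{expel}(a) with $\chi=1$, there are $\xi_i^*\in[-1,1]$ with $|b_i+\lambda_i\xi_i^*|\le C$. So the gradient of $V$ is bounded at $\xi^*$. Since the Hessian is Lipschitz, (iii) gives $\lambda_1\to-\infty$. But then $-\partial_{\xi_1}V=|\lambda_1|(\xi_1-\xi_1^*)+O(1)$. Lemma \ref{expel}(b), applied to the coordinate $\xi_1-\xi_1^*$, gives $1\le C|\lambda_1|^{-1/8}$, a contradiction.

\step{III} \emph{A quartic potential satisfying \textup{(ii)}.} On $\R^7$ consider
\[
 V=\frac13x_1z^3+\frac12x_2z^2+\frac12(x_1x_3-x_2^2)w_1^2+\frac12(x_2-x_3^2)w_2^2-\ell^2(z^2+w_1^2+w_2^2).
\]
Suppose $g_k\mathcal M$ is a Maxwellian singular sequence. Apply Lemma \ref{expel}(b) with $\chi=1$ to $\ell$, $w_1$ and $w_2$ in turn. It shows that $(z,w_1,w_2)$ is bounded on $B_k$, and that each of the functions $x_1x_3-x_2^2$ and $x_2-x_3^2-2\ell^2$ is at least $-C$ somewhere in $B_k$. Hence on $B_k$
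\[
 \comi{x_3}^2+\ell^2\le C\comi{x_2},\qquad\comi{x_2}^2\le C\comi{x_1}\comi{x_3}.
\]
It follows that $|x_1|\to+\infty$ and that $\theta=(x_2-2\ell^2)|x_1|^{-2/3}$ is bounded. In the variable $Z=x_1^{1/3}z$, the part of $V$ that depends on $z$ is $Z^3/3+\theta Z^2/2$. The Witten Laplacian of this function on the line is a Schr\"odinger operator with a confining quartic potential. Its kernel is trivial, because $e^{-Z^3/6-\theta Z^2/4}\notin L^2(\R)$. So its lowest eigenvalue is a positive continuous function of $\theta$. Keeping only the $z$-component of $d_V$, we get $\norm{d_Vg_k}^2\ge C^{-1}\inf_{B_k}|x_1|^{2/3}\to+\infty$, a contradiction.

\step{IV} \emph{This potential does not satisfy \textup{(i)}.} Let $B_k$ be centered at the point where $(x_1,x_2,x_3)=(4k^3,k^2,k/2)$ and the other coordinates vanish. With $Z=kz$, we have on $B_k$
\[
 V=\big(\tfrac43+o(1)\big)Z^3+\big(\tfrac12+o(1)\big)Z^2+\big(\tfrac12+o(1)\big)k^4w_1^2+\big(\tfrac38+o(1)\big)k^2w_2^2.
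\]
For $Z\ge-\frac14$ we have $\frac43Z^3+\frac12Z^2\ge\frac16Z^2$, and the value at $Z=-\frac14$ is $\frac1{96}$. Let $\Theta$ be smooth, with $\Theta(0)=1$ and $\Theta=0$ on $[\frac1{100},+\infty[$. Let $\chi$ be smooth and supported in the ball of radius $1/2$, with $\chi(0)=1$. Put
\[
 u_k=\mathbf 1_{B_k\cap\{Z>-1/4\}}\ \chi(x_1-4k^3,x_2-k^2,x_3-k/2,\ell)\,\Theta(H).
\]
The variables $Z$, $k^2w_1$, $kw_2$ and $y$ are bounded on the support of $u_k$, and $u_k$ vanishes near $Z=-\frac14$. Hence $u_k\in C_0^\infty(B_k\times\R^7)$. In these variables, together with the arguments of $\chi$, the function $u_k$ has a nonzero limit. So \eqref{vol} holds. Since $XH=0$, we also have $|Pu_k|\le C$. Thus $u_k/\norm{u_k}$ is a singular sequence, and $P$ does not have a compact resolvent.
\end{proof}

\end{document}
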